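# The residual spectrum with generic cuspidal support over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split almost simple group over a global function field. Let $\sigma_0$ be a tempered generic cuspidal representation of a Levi subgroup, with elliptic parameter and arbitrary ramification. We prove Arthur's prediction that every residual representation built from $\sigma_0$ has a discrete Arthur parameter. We also give a criterion for the base point of the packet to be residual, in which central zeros of $L$-functions enter through an Euler class and Arthur's sign character. The proof reduces the intertwining operators at each place to those of the unramified principal series of an endoscopic group.

**Contents.** 1. Introduction. 2. Residues and factorizations. 3. Intertwining operators for generic blocks. 4. Endoscopic groups for $L$-parameters. 5. Computations of $L$-factors. 6. Arthur's conjecture for generic cuspidal support.

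## 1. Introduction

Let $F$ be the function field of a smooth projective curve $\mathcal X$ over $\mathbb F_q$, with adeles $\mathbb A$. Let $G$ be a split almost simple $F$-group, with dual group $G^\vee$, and write $\mathfrak g=\operatorname{Lie}G^\vee$. Let $M$ be a proper standard Levi subgroup, and put $T=Z(M^\vee)^\circ$ and $\mathfrak t=\operatorname{Lie}T$. This paper locates the square-integrable residues of Eisenstein series induced from generic cusp forms on $M$.

Fix a pinning of $G$, a nontrivial character of $\mathbb A/F$, and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. We call a space of cusp forms *generic* if it is orthogonal to all cusp forms whose Whittaker function vanishes. Throughout, $\sigma_0$ is an irreducible generic space of cusp forms on $M(\mathbb A)$, tempered at every place, and $\varphi:W_F\to M^\vee$ is a parameter attached to it by V. Lafforgue [VL]. We assume that $\varphi$ is elliptic, so that $T$ is a maximal torus of
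$$J=Z_{G^\vee}(\varphi)^\circ .$$
Temperedness and ellipticity are expected to follow from genericity. When $M$ has only factors of type $A$, they follow from [LL].

For $c\in\mathfrak t_{\mathbb R}$ put $\sigma=\sigma_0\otimes|\cdot|^c$. Let $\Pi_\sigma$ be the part of the discrete spectrum of $L^2(G(F)\backslash G(\mathbb A))$ with cuspidal support $(M,\sigma)$. Arthur's conjectures make the following prediction.

**Conjecture 1.1** ([Ar]). *If $\Pi_\sigma\ne0$, then $\varphi$ extends to a homomorphism $\psi:W_F\times\mathrm{SL}_2(\mathbb C)\to G^\vee$ with finite centralizer $\mathcal S_\psi$, such that $d\psi(\operatorname{diag}(1,-1))=2c$.*

For a converse we need some notation. Write $U(i)$ for the $i$-eigenspace of $c$ on a module $U$, and put
$$H=Z_J(c),\qquad V=(\operatorname{Lie}J)(1).$$
Let $\mathbf Y$ be the generalized $q^{1/2}$-eigenspace of Frobenius on $H^1(\mathcal X_{\overline{\mathbb F}_q},j_*\mathfrak g)$, where $j_*\mathfrak g$ is the middle extension of $\operatorname{Ad}\circ\varphi$. The cup product $\omega$ makes it a symplectic $Z_{G^\vee}(\varphi)$-module. Put $Y=\mathbf Y(-\frac12)$. Its dimension is the order of $L(s,\mathfrak g(-\frac12)\circ\varphi)$ at $s=\frac12$.

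Let $\mathcal B$ be the variety of $H$-conjugates of parabolic subgroups of $G^\vee$ with Levi factor $M^\vee$. If $P$ has Levi factor $M^\vee$, let $Y_P\subset Y$ be the sum of the weight spaces whose weights occur in the nilradical of $P$. This extends to an $H$-equivariant subbundle on $\mathcal B$. We define $V_P$ in the same way.

Given $\psi$, with nilpotent element $x_\psi\in V$, the variety
$$\mathcal B_\psi=\{P\in\mathcal B: x_\psi\in V_P\}$$
is smooth and projective. The quadratic form $\omega(y,x_\psi y)$ on $Y$ is nondegenerate, and $Y_P$ is isotropic for $P\in\mathcal B_\psi$. After orienting $Y$, let
$$\operatorname{eu}_\psi\in H^*(\mathcal B_\psi,\mathbb C)$$
be the Euler class of the real form of the orthogonal bundle $Y_P^\perp/Y_P$. The group $\mathcal S_\psi$ acts on this class through $\varepsilon_\psi=\det(\cdot\,|Y)$, which is Arthur's sign character (Remark 5.2).

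Finally, conjugate $(M,\sigma)$ so that $c$ is dominant, and let $M_c\supset M$ be the Levi subgroup it defines. Let $\delta_v$ be the generic summand of the representation of $M_c(F_v)$ induced from $\sigma_{0,v}$. Let $\pi_v$ be the Langlands quotient attached to $(\delta_v,c)$, and put $\pi_\psi=\bigotimes_v\pi_v$.

**Theorem 1.2.** *Let $G$, $M$ and $\sigma_0$ be as above.*

*(a) Conjecture 1.1 is true. Moreover, $\Pi_\sigma\neq0$ implies $\operatorname{eu}_\psi\ne0$.*

*(b) Let $\psi$ be as in Conjecture 1.1. The multiplicity of $\pi_\psi$ in $\Pi_\sigma$ is at most one. It is one if $L(\frac12,\mathfrak g(-\frac12)\circ\varphi)\neq0$.*

*(c) Suppose also that $\sigma$ and the $M^\vee$-conjugacy class of $\varphi|\cdot|^c$ have the same stabilizer in $N_G(M)/M$. Then $\pi_\psi$ occurs in $\Pi_\sigma$ if and only if $\operatorname{eu}_\psi\neq0$ and $\varepsilon_\psi=1$.*

There is no restriction on the level or the characteristic. We do not treat number fields or non-generic cusp forms, and we do not compute the multiplicities of the other members of the packet.

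For example, take $G=E_8$ and $M$ of type $A_1$, and let $\varphi$ have dense image in the root $\mathrm{SL}_2$. Then $J=E_7$. Residual representations can occur only at the six points given by the distinguished nilpotent orbits of $E_7$. All six occur if the standard $L$-function of $\varphi$ is nonzero at $\frac12$.

The residual spectrum of $\mathrm{GL}_n$ is due to Mœglin and Waldspurger [MW1]. For classical groups see Mœglin [Mo], and for $G_2$ see Kim [Ki]. For maximal $M$, Theorem 1.2 follows from the Langlands–Shahidi method [Sh, Lo]. Spherical Eisenstein series on the Borel subgroup are treated by Kazhdan and Okounkov [KO1], by De Martino, Heiermann and Opdam [DHO], and by Hegde [Heg].

The closest work is [KO2]. It expresses the inner product of everywhere unramified Eisenstein series over a function field through spinor bundles, and refers to a sequel for the spectral analysis. The new content of Theorem 1.2 is the case of ramified cusp forms on Levi subgroups that are neither minimal nor maximal, uniformly in $G$. The difficulty there is that Langlands' contour shifts can meet both the zeros of global $L$-functions and the poles of ramified local operators.

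We handle the local operators with the idea behind Ricci's proof of the formal degree conjecture for principal series [Ri], which goes back to Roche [Ro]. A ramified Bernstein block is governed by a unipotent block of an endoscopic group, and the roots outside that group contribute only $\varepsilon$-factors. Ricci uses this to transport the local Plancherel measure. We apply it at all places at once, to the automorphic Plancherel measure. The form we need concerns intertwining operators in all generic blocks, and we prove it without types in Sections 3 and 4.

Section 5 computes the global scalar factors. In Section 6 the local and global factors combine into the character of a sheaf on a commuting variety. The residue of such a character is computed in Section 2. Using the geometry of the dual group, and spinors for the zeros, is the idea of [KO1, KO2]. Our residue is modelled on those of Heckman–Opdam [HO] and Jeffrey–Kirwan [JK].

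## 2. Residues and factorizations

Let $(\ ,\ )$ be the Killing form of $\mathfrak g$, and let $\mathcal O$ be the ring of formal power series in $u\in\mathfrak t$. We write $\sim$ for equality up to a unit of $\mathcal O$. For a $T$-module $U$ with weights $a$, put
$$\lambda(U)=\prod_a(1-e^{-a(u)}).$$
We write $K^T$ for the complexified $K$-theory of equivariant coherent sheaves, and $\hat K^T=K^T\otimes_{R(T)}\mathcal O$. We use the formalism of [CG, Ch. 5].

### 2.1. A residue formula

Fix $\rho\in\mathfrak t_{\mathbb R}$ on which no nonzero weight of $\mathfrak g$ vanishes. Let $U_+$ be the part of $U$ on which $\rho$ is positive, and let $B\subset H$ be the Borel subgroup with nilradical $\mathfrak h_+$.

**Definition 2.1.** Let $\Phi=p/d$, with $p$ holomorphic near $0$ and $d$ a product of nonzero weights of $\mathfrak g$. For small $\delta>0$ put
$$I_t(\Phi)=\int_{\operatorname{Re}u=\rho/t,\ |\operatorname{Im}u|\le\delta}\Phi(u)\,e^{t(2(c,u)+(u,u))}\,du,$$
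where $du$ gives the compact torus volume one. We write $\operatorname{Res}\Phi=r$ if $I_t(\Phi)=r+O(t^{-1/2})$ as $t\to\infty$.

On the contour we have $|d|\gg t^{-\deg d}$. So $\operatorname{Res}\Phi=0$ when $p$ vanishes to order greater than $2\deg d$. The definition therefore makes sense for $p\in\mathcal O$.

Let $V^\circ$ be the set of $x\in V$ such that $(x,2c)$ extends to an $\mathfrak{sl}_2$-triple in $\operatorname{Lie}J$. It is empty or a single open $H$-orbit, with reductive stabilizers. Let $E$ be an $H$-submodule of a finite-dimensional $J$-module. Assume that its weights occur in $\mathfrak g$ and are negative on $c$. Put
$$\mathcal C=\{(x,\xi)\in V_+\oplus E_+:\ x\xi=0\}.$$
If $x\in V^\circ$, then $x\xi=0$ forces $\xi=0$. Hence a class $\alpha\in K^T(\mathcal C)=K^B(\mathcal C)$ induces a class $\alpha_x$ on $\mathcal B_x^+=\{gB:x\in gV_+\}$.

**Proposition 2.2.** *For $\alpha\in\hat K^T(\mathcal C)$, the residue of $\lambda(\mathfrak h_+)\operatorname{ch}\alpha$ exists. It is zero unless some $x\in V^\circ$ has finite stabilizer $H_x$. In that case it equals $|H_x|^{-1}\chi(\mathcal B_x^+,\alpha_x)$.*

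Here $\operatorname{ch}\alpha$ is the $T$-character of global sections, a rational function with denominator $\lambda(V_+\oplus E_+)$.

*Proof.* Both sides depend on finite jets, so we may take $\alpha$ to be a $B$-equivariant sheaf.

**Step 1: Multiplicities.** Extending the integral to all $\operatorname{Im}u$ makes an exponentially small error. The extended integral is the constant term of $\lambda(\mathfrak h_+)\operatorname{ch}\alpha\cdot g_t$, where $g_t$ is the periodization of the Gaussian to $T$. The Fourier coefficient of $g_t$ at $\mu$ is a constant times $t^{-\dim T/2}e^{-|\mu-2tc|^2/4t}$.

As $g_t$ is invariant under the Weyl group $W(H)$, we can expand it in irreducible characters, $g_t=\sum_\mu\gamma_t(\mu)\operatorname{ch}U_\mu$. By Borel–Weil–Bott, the constant term is $\sum_i(-1)^iS_t(H^i(H/B,\alpha))$, where
$$S_t(\mathcal M)=\sum_\mu\gamma_t(\mu)\dim(\mathcal M\otimes U_\mu)^H .$$
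These cohomology groups are finitely generated equivariant modules on the affine variety $\Lambda=H\mathcal C$. Their multiplicities grow polynomially, because $\mathbb C[\Lambda]\subset\operatorname{Ind}_B^H\mathbb C[\mathcal C]$.

Call $\mathcal M$ *negligible* if the $\mu$ that contribute lie within bounded distance of finitely many polyhedral cones not containing $c$. Then $S_t(\mathcal M)$ is exponentially small.

**Step 2: Modules supported outside $V^\circ$ are negligible.** Let $X\subset\Lambda\setminus V^\circ$ be closed, irreducible and $H$-stable. The $\mu$ admitting a nonzero equivariant map $X\to U_\mu$ form a finitely generated monoid. By dévissage, it suffices to show that $c$ is not in the cone it spans.

Suppose that $c=\sum s_i\mu_i$ with $s_i>0$. The $\mu_i$ are dominant and $c$ is orthogonal to the roots of $H$, so the $\mu_i$ are characters of $H$. Choose nonzero semi-invariant functions of these weights, and a point $(x,\xi)\in X$ where none vanishes.

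Complete $x$ to a graded $\mathfrak{sl}_2$-triple, with neutral element $h\in\mathfrak h$. After conjugation, $h\in\mathfrak t_{\mathbb R}$. Then $\nu=h/2-c$ is nonzero and commutes with the triple. Hence $(h,\nu)=0$ and $(c,\nu)=-(\nu,\nu)<0$.

On the other hand, $h$ is non-negative on $\ker x$ and $c$ is negative on $E$. So $\exp(-s\nu)(x,\xi)$ converges as $s\to+\infty$. This gives $\mu_i(\nu)\ge0$ for all $i$, a contradiction.

**Step 3: The open orbit.** Suppose $V^\circ\neq\emptyset$. By Step 2 and the localization sequence, it suffices to treat $\mathcal M=\mathbb C[V]\otimes U$ with $U$ finite-dimensional. The function
$$\Delta(x)=\prod_{j>0}\det\big((\operatorname{ad}x)^{2j}:\mathfrak g(-j)\to\mathfrak g(j)\big)^{2j}$$
is semi-invariant of weight $2c$. It is nonzero on $V^\circ$, and zero elsewhere by the argument of Step 2. So $\mathbb C[V^\circ]/\mathbb C[V]$ is filtered by copies of $\mathbb C[V]/(\Delta)$ with weights shifted by $-2kc$, $k\geq1$. It is therefore negligible.

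Finally, $S_t(\mathbb C[V^\circ]\otimes U)$ is the average of $g_t\operatorname{ch}U$ over a maximal compact subgroup of $H_x$. There $g_t$ has Gaussian decay away from $1$, and $g_t(1)\to1$ exponentially. Up to $O(t^{-1/2})$, the average is $\dim U/|H_x|$ if $H_x$ is finite, and $0$ otherwise. The fibre at $x$ of $\sum(-1)^iH^i(H/B,\alpha)$ has dimension $\chi(\mathcal B_x^+,\alpha_x)$, which gives the formula. ∎

### 2.2. Factorizations

A *factorization* of an invariant function $Q$ is an equivariant $\mathbb Z/2$-graded vector bundle $\mathcal P$ with an odd endomorphism $D$ such that $D^2=Q$ [Ei]. Its class is $[\mathcal P]=[\mathcal P^0]-[\mathcal P^1]$. Its *support* is the complement of the open set where its identity is locally null-homotopic. Under tensor products the functions add. Null-homotopies persist under pullbacks and tensor products.

If $Q=0$, then $\mathcal P$ is a periodic complex. Taking even minus odd homology of $\mathcal P\otimes-$ lifts multiplication by $[\mathcal P]$ to an $R(T)$-linear map into the $K$-theory of the support.

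**Lemma 2.3.** *Let a torus act on a smooth quasi-projective variety, and let $\mathcal F$ be an equivariant coherent sheaf killed by an invariant function $Q$. Then $Q$ has a factorization of class $[\mathcal F]$, supported on the critical locus of $Q$.*

*Proof.* Adjoin to the structure sheaf an exterior variable $\iota$ with $d\iota=Q$. Resolve $\mathcal F$ as a dg-module over this algebra by equivariant vector bundles. By smoothness, a sufficiently distant truncation is still a complex of vector bundles. Take $D=d+\iota$. Differentiating $D^2=Q$ shows that each partial derivative of $Q$ acts locally null-homotopically. ∎

For a quadratic form $Q$ on $Y$ and an isotropic subspace $I$, let
$$\mathbb S(Q,I)=\mathrm{Cl}(Y,Q)/\mathrm{Cl}(Y,Q)I,$$
with $D$ given at $y\in Y$ by left multiplication by $y$. This is a factorization of $Q$, defined in families, with class $\lambda((Y/I)^*)$.

**Lemma 2.4.** *(a) The support of $\mathbb S(Q,I)$ lies in $I\cap\operatorname{rad}Q$.*

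*(b) Let $Q$ be nondegenerate. The homology of $\mathbb S(Q,I)\otimes\mathbb S(-Q,I')$ defines a class $\gamma$ on a product of isotropic Grassmannians. Its Chern character is*
$$b(I)\operatorname{eu}(I^\perp/I)\boxtimes b(I')\operatorname{eu}(I'^\perp/I'),$$
*where $b(I)$ is an invertible polynomial in the Chern classes of $I$.*

*Proof.* (a) Contraction with a linear form $l$ that vanishes on $I$ is a null-homotopy of $l(y)$. Left multiplication by $y'$ is a null-homotopy of $2Q(y,y')$.

(b) If $\dim Y$ is odd, the volume element of the Clifford algebra gives an odd automorphism of the complex. Then $\gamma=0$, and the Euler classes vanish too.

If $\dim Y$ is even, work equivariantly for a maximal torus of $\mathrm{SO}(Y)$. We have $\gamma\,\lambda(Y)=\lambda((Y/I)^*)\lambda((Y/I')^*)$. The top Chern class of $Y$ is $\pm\operatorname{eu}(Y)^2$, and that of $Y/I$ is $\pm\operatorname{eu}(Y)\operatorname{eu}(I^\perp/I)$. The equivariant cohomology is torsion-free, so we may cancel $\operatorname{eu}(Y)^2$. ∎

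## 3. Intertwining operators for generic blocks

For a standard Levi subgroup $L$, put $T_L=Z(L^\vee)^\circ$. Let $W(L)$ be the set of Weyl group elements that send the simple roots of $L$ to simple roots. For $w\in W(L)$, let $\mathfrak u_w$ be the nilradical of the parabolic subgroup with Levi factor $L^\vee$ that $w$ makes standard. Let $\bar w$ index the opposite one. For a $T_L$-module $U$, let $U_w$ be the sum of the weight spaces whose weights occur in $\mathfrak u_w$.

Fix a place $v$. We realize generic representations in their Whittaker models, and use Tits representatives and self-dual measures. For an irreducible generic representation $\tau$ of $L(F_v)$, let $I(\tau)$ be the normalized induction and $A(w,\tau):I(\tau)\to I(w\tau)$ the standard operator.

The Jacquet integral $\Omega(\tau)$ is holomorphic and nowhere zero in unramified twists of $\tau$ [CS]. The local coefficient $C(w,\tau)$ of [Sh] is defined by requiring that
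$$R(w,\tau)=C(w,\tau)A(w,\tau)\quad\text{satisfies}\quad\Omega(w\tau)R(w,\tau)=\Omega(\tau).$$
By generic irreducibility, the operators $R$ satisfy the cocycle relation.

Now let $\tau$ be supercuspidal, with stabilizer $W_\tau\subset W(L)$. We use the following result of Harish-Chandra; see [Wa, §IV] and [Hei, §1].

> **(HC)** Let $s\in W(L)$ cross a single wall. The poles of $A(s,\tau)$ are simple, and they are the zeros of $C(s,\tau)C(s^{-1},s\tau)$. At a pole, $s$ is a reflection fixing $\tau$, and the residue is a scalar.

In this section $u\in\operatorname{Lie}T_L$, and $\mathcal O$ is the corresponding power series ring. Put $\tau_u=\tau\otimes|\cdot|^u$ and $w\tau_u=w(\tau_u)$. Write $R_{w|w'}:I(w'\tau_u)\to I(w\tau_u)$, and likewise $A_{w|w'}$ and $C_{w|w'}$. Let $\mathcal I(\tau)$ be the space of formal germs of sections along the orbit of $\tau$. Its elements are the families
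$$f_w(u)\in I(w\tau_u),\qquad f_{wy}(u)=f_w(yu)\quad(w\in W(L),\ y\in W_\tau).\tag{1}$$

**Definition 3.1.** Let $J_v$ be a connected complex reductive group with maximal torus $T_L$, whose roots are weights of $\mathfrak g$ and are permuted by $W_\tau$. Let $\mathfrak h_v$, $V_v$, $V_v^*$ be the eigenspaces of $\operatorname{Re}\tau$ on $\operatorname{Lie}J_v$ for the eigenvalues $0$, $1$, $-1$. We call $J_v$ an *endoscopic dual group* for $\tau$ if, for all $w,w'$,
$$C_{w|w'}\sim\frac{\lambda(\mathfrak h_{v,w'}\cap\mathfrak h_{v,\bar w})}{\lambda(V_{v,w'}\cap V_{v,\bar w})}.\tag{2}$$

Thus the roots outside $J_v$ contribute only units. Let $H_v\subset J_v$ be the connected group with Lie algebra $\mathfrak h_v$. By (HC), $W(H_v)\subset W_\tau$.

Let $\mathcal B_v$ be the disjoint union of one flag variety of $H_v$ for each coset in $W(L)/W(H_v)$. Its $T_L$-fixed points are indexed by $W(L)$, the point $w$ having nilradical $\mathfrak h_{v,w}$. Let $\widetilde V_v\subset V_v\times\mathcal B_v$ be the homogeneous bundle with fibre $V_{v,w}$ at $w$.

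Fix $w''\in W(L)$. Let $Z_v\subset\widetilde V_v\times V_{v,w''}$ be the locus where the two vectors $x',x''\in V_v$ agree. For a class $\kappa$ on $Z_v$, let $\kappa(w)$ be the restriction of its direct image to the fixed point $(0,w,0)$.

**Theorem 3.2.** *Let $f\in\mathcal I(\tau)$, and let $l$ be a formal family of smooth linear forms on $I(\bar w''\tau_u)$. There is $\kappa\in\hat K^{T_L}(Z_v)$ such that, for all $w\in W(L)$,*
$$l(R_{\bar w''|w}f_w)=\frac{\kappa(w)}{\lambda(V_{v,w})\lambda(V_{v,w''})}.$$

*Proof.* We drop the subscript $v$. Put $R'_{w|w'}=\lambda(V_w^*)\lambda(V^*_{w'})^{-1}R_{w|w'}$ and
$$\Theta(f)_w=\lambda(V^*)\,(R'_{\bar w''|w}f_w)(1)=\lambda(V^*_{\bar w})\lambda(V^*_{\bar w''})\,(R_{\bar w''|w}f_w)(1).$$
Let $\mathcal W$ be the space of $\bar w''\tau$, and let $\mathcal K$ be the module of all families $(\kappa(w))_w$. We show that $\Theta(f)\in\mathcal K\otimes\mathcal W$. This suffices, for two reasons. The form $l$ is a finite combination of evaluations at points of $G(F_v)$. And $V^*_{\bar w}$ is dual to $V_w$, so their $\lambda$-classes differ by a line bundle on $\mathcal B_v$, up to sign.

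**Step 1: Rank one.** Let $w,w'$ be separated by one wall. At most one root $b$ of $J_v$ lies in $\mathfrak u_{w'}$ and not in $\mathfrak u_w$. Define $\mathcal Tf$ by the following table, extended to $wW_\tau$ by (1) and by zero elsewhere.

| Case | $(\mathcal Tf)_w$ | Operation on $K$-theory |
|---|---|---|
| $b$ is a weight of $V$ | $R'_{w\vert w'}f_{w'}$ | pullback to a divisor |
| $b$ is a weight of $V^*$ | $(1-e^{b})R'_{w\vert w'}f_{w'}$ | direct image from a divisor |
| $b$ is a root of $\mathfrak h$ | $\dfrac{R'_{w\vert w'}f_{w'}}{1-e^{b}}+\dfrac{f_w}{1-e^{-b}}$ | $\mathrm{pr}^*\mathrm{pr}_*$ for the $\mathbb P^1$-fibration of $b$ |
| otherwise | $R'_{w\vert w'}f_{w'}$ | identity |

By (2), the operator applied to $f_{w'}$ is always a unit times $A_{w|w'}$. By (HC) it is regular, except in the third case. In that case $R'=R$ is a scalar on the wall $b=0$. The scalar is $1$, since $R$ preserves $\Omega$. Also $f_w=f_{w'}$ on the wall, by (1). So the two poles cancel, and $\mathcal T$ preserves $\mathcal I(\tau)$.

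By the cocycle relation, $\mathcal T$ acts on $\Theta(f)$ by the same formulas with $R'$ omitted. These are the fixed point formulas for the operations in the last column, between the components of $\widetilde V$ through $w'$ and $w$. Those operations preserve support in $Z$. Hence $\mathcal T$ preserves the condition $\Theta(f)\in\mathcal K\otimes\mathcal W$.

**Step 2: The open cell.** Given $z\in\mathcal O\otimes\mathcal W$, choose a germ $\eta$ at $w''\tau$, supported in the open Bruhat cell, with $(A_{\bar w''|w''}\eta_{w''})(1)=z$. Then $\Theta(\eta)$ has a single nonzero entry, at $w''$. By (2) this entry is a unit times $\lambda(\mathfrak h_{w''})\lambda(V_{w''})z$. So it comes from the structure sheaf of the fibre of $Z$ over $w''$.

Apply to $\eta$ the operators $\mathcal T$ along a minimal gallery from $w''$ to $w$, and adjust $z$ by a unit. We obtain $f'$ with
$$\Theta(f')\in\mathcal K\otimes\mathcal W,\qquad (A_{\bar w''|w}f'_w)(1)=z.$$
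All other nonzero entries of $\Theta(f')$ are strictly closer to $w''$. Here distance is the length of $ww''^{-1}$.

**Step 3: Induction.** Let $w$ be at maximal distance from $w''$ with $\Theta(f)_w\ne0$. We claim that $(A_{\bar w''|w}f_w)(1)$ is regular.

By the geometric lemma [BZ], the Jacquet module of $I(w\tau_u)$ for the Levi subgroup $\bar w''L$ is filtered by the representations $xw\tau_u$, in order of the length of $x$. The map $f\mapsto(A(x)f)(1)$ kills the steps after $x$, and identifies the graded piece at $x$ with $xw\tau_u$.

Since $\mathcal O$ is complete, the Bernstein centre splits this module according to the isomorphism class of $xw\tau$. In the summand of $\bar w''\tau$, the steps correspond to the entries of $\Theta(f)$ indexed by $wW_\tau$. Shorter $x$ correspond to entries farther from $w''$, and these vanish. So the image of $f_w$ lies in the step of $x=\bar w''w^{-1}$, which proves the claim.

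We can therefore subtract an element $f'$ from Step 2 to remove the entry at $w$, and conclude by induction. ∎

## 4. Endoscopic groups for $L$-parameters

We use the following results.

1. Every irreducible representation $\pi$ of a split reductive group over $F_v$ has a semisimple parameter $\varphi_\pi$. This is compatible with parabolic induction, twists, central characters, products, homomorphisms inducing isomorphisms of adjoint groups, and the correspondence for $\mathrm{GL}_n$. The parameter of $\sigma_{0,v}$ is the semisimplification of $\varphi|_{W_{F_v}}$ [GeLa].
2. If $\pi$ is tempered, then $\varphi_\pi$ comes from a parameter of $W_{F_v}\times\mathrm{SL}_2$ that is bounded on $W_{F_v}$ [GHS].
3. For generic supercuspidal $\tau$, the function $C(w,\tau)$ equals $\gamma\big(0,(\mathfrak u_1/\mathfrak u_1\cap\mathfrak u_w)\circ\varphi_\tau\big)$, up to a factor without zeros or poles in $\tau$ [Lo, GaLo].
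4. Since $\varphi$ is pure of weight zero, its Weil–Deligne parameter at every place corresponds to a parameter as in item 2 [De, 1.8.4].

**Lemma 4.1.** *Suppose that the simple factors of $L$ are classical, and let $\tau$ be unitary, generic and supercuspidal. Then $\varphi_\tau$ is bounded and elliptic.*

*Proof.* Since the central character is unitary, the assertion concerns only the image of $\varphi_\tau$ in $L^\vee_{\rm ad}$. By item 1 we may assume that $L$ is $\mathrm{GL}_n$, $\mathrm{Sp}_{2n}$ or $\mathrm{GSpin}_m$. The first case is known.

In the other cases, let $r$ be the standard representation of $L^\vee$, with similitude character $\nu$. By item 2, $r\circ\varphi_\tau$ comes from $\bigoplus_i\varrho_i\boxtimes S_{d_i}$, with $\varrho_i$ irreducible and bounded and $\dim S_d=d$.

Fix one constituent $\varrho$, with supercuspidal representation $\tau_\varrho$ of $\mathrm{GL}_k$. Consider $\tau_\varrho|\cdot|^z\otimes\tau$ on a maximal Levi subgroup of a larger group of the same type. By item 3, its local coefficient has a zero at $z=(1-d_i)/2$ for each $i$ with $\varrho_i\cong\varrho$. No cancellation occurs, since the numerators of the $\gamma$-factors have poles only in $\operatorname{Re}z>0$.

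A zero of $C$ gives a pole of $A$ of at least the same order. By (HC) there is only one such $i$, it has $d_i=1$, and $\varrho\cong\varrho^\vee\nu$. So $r\circ\varphi_\tau$ is a multiplicity-free sum of bounded $\nu$-self-dual representations. Its centralizer in $L^\vee$ is therefore finite modulo the centre. ∎

For the rest of this section, assume that $M$ is not maximal. Let $(L,\tau)$ be the supercuspidal support of $\sigma_v$. Write $\operatorname{Re}\tau=c+c_v$, and choose the representative for which $c_v$ is antidominant in $M$. For $w\in W(M)$ and $u\in\mathfrak t$, put
$$\ell_{v,w}(u)=L_v(1,\mathfrak u_w\circ\varphi|\cdot|^{c+u}).$$

**Proposition 4.2.** *There are an endoscopic dual group $J_v$ for $\tau$, an $\mathfrak{sl}_2$-triple $(n^+,2c_v,n^-)$ in $\operatorname{Lie}J_v$, and an embedding $J\to J_v$ that is the identity on $T$ and centralizes the triple. Moreover,*
$$\ell_{v,w}^{-1}\sim\lambda(E_{v,w}),\qquad\text{where}\quad E_v=V_v^*\cap\ker\operatorname{ad}n^+.\tag{3}$$

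*Proof.* Let $\tau_0$ be the unitary part of $\tau$. If $L$ has classical factors, take $J_v=Z_{G^\vee}(\varphi_{\tau_0})^\circ$. Lemma 4.1 shows that $T_L$ is a maximal torus, and item 3 gives (2). After conjugation in $M^\vee$, the semisimplification of $\varphi|_{W_{F_v}}$ is $\varphi_{\tau_0}|\cdot|^{c_v}$. Let $n^+$ be the monodromy operator. Item 4 gives the triple, which $J$ centralizes because it centralizes $n^+$ and $c_v$. Formula (3) follows from the definition of the local factor.

The only other case is $G=E_8$ with $L=M$ of type $E_6$. Here the nonzero weights of $T$ form a root system of type $G_2$. Apply the argument of Lemma 4.1 to each weight $a$. It shows that the $W_{F_v}$-invariants of the bounded parameter in $\mathfrak g_a$ have dimension at most one. It also shows that $s_a$ fixes $\tau_0$ when they are nonzero.

Hence these $a$ form a root system $\Phi_v$. Let $J_v$ be the reductive group with torus $T$ and roots $\Phi_v$, and take $n^\pm=0$. Then (2) and (3) hold.

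The roots of $J$ form a subsystem of $\Phi_v$, and $J$ embeds in $J_v$ if this subsystem is additively closed. This can fail only if $\Phi_v=G_2$ and $J$ has exactly the short roots. But then the brackets of opposite invariant weight spaces all lie in $\mathfrak t$. These spaces and $\mathfrak t$ would span a Lie algebra of type $G_2$ in which the short roots span a subalgebra with $\mathfrak t$, which is impossible. ∎

The element $c+c_v$ acts by $-1$ on $E_v$, and $c_v$ is non-negative there. So all eigenvalues of $c$ on $E_v$ are at most $-1$.

From now on $u\in\mathfrak t$. The $T$-fixed points of $\mathcal B$ are indexed by $W(M)$. Fix $w',w''\in W(M)$, let $\mathcal B'$ be the $H$-orbit of $w'$, and put
$$Z=\{(P,x)\in\mathcal B'\times V_{w''}:x\in V_P\},\qquad D_v=V_v\cap\operatorname{im}\operatorname{ad}n^+.$$

**Proposition 4.3.** *(a) The group $W(H)$ fixes $\sigma$.*

*(b) Let $f(u)\in I(w'\sigma_{v,u})$ be a formal section, and put $f_{w'y}(u)=f(yu)$ for $y\in W(H)$. Let $l$ be a formal family of smooth linear forms on $I(\bar w''\sigma_{v,u})$. Then, for $w\in w'W(H)$,*
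$$l(R_{\bar w''|w}f_w)=\frac{\sum_ip_i\,[\mathcal P_i](w)}{\lambda(V_{v,w})\lambda(V_{v,w''})}.$$
*Here $p_i\in\mathcal O$, and the $\mathcal P_i$ are $T$-equivariant periodic complexes on the total space of $E_v\oplus D_{v,P}\oplus D_{v,w''}$ over $Z$. In fibre coordinates $(\xi,d',d'')$, they are supported on*
$$d'=d''=0,\qquad\xi\in E_{v,w''},\qquad[x,\xi]=0.$$

*Proof.* (a) A representative of $y\in W(H)$ normalizes the connected group $Z_{H_v}(T)$. Multiplying by an element of that group, we get an element that normalizes $T_L$. Its class $\tilde y\in W(H_v)\subset W_\tau$ acts on $\mathfrak t$ as $y$. Thus $y$ preserves the supercuspidal support of $\sigma_v$. It fixes $\sigma_v$, the only generic representation with that support. This holds at every place, and the generic cuspidal spectrum is multiplicity-free.

(b) The Jacquet integral for $M$ maps $I^M(\tau)$ onto a space of Whittaker functions containing the model of $\sigma_v$. By induction in stages, these maps intertwine the operators $R(x)$ for $x\in W(M)$.

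By (2) and (HC), the operators $R$ of $M$ that start from an antidominant point are regular. They induce the identity on Whittaker functions. So we can lift $f$ to a germ in $\mathcal I(\tau)$. We can also lift $l$ to a family of linear forms on the induction from the parabolic subgroup opposite to $w''\in W(L)$.

Apply Theorem 3.2 at the points $w'\tilde y$, and restrict to $\mathfrak t$. By antidominance, the denominators have no zero $T$-weights. The inclusion $H\subset H_v$ gives a map $\beta:\mathcal B'\to\mathcal B_v$. The points $\beta(w'y)$ and $w'\tilde y$ lie in one $Z_{H_v}(T)$-orbit, so a $T$-equivariant class has the same restriction to both. We obtain the stated formula with numerator $\kappa(\beta(w))$.

Write $\kappa$ as a combination of sheaves on $Z_v$. By Lemma 2.3, each has the class of a factorization of $(x'-x'',\zeta)$ on $\widetilde V_v\times V_{v,w''}\times V_v^*$, where $\zeta\in V_v^*$. At a critical point,
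$$x'=x'',\qquad\zeta\perp V_{v,w''},\qquad[x',\zeta]=0.\tag{4}$$
The last equation comes from differentiating along the action of $H_v$ on $\widetilde V_v$. Pull back along the $T$-equivariant map given by $\beta$ and
$$x'=x+d',\qquad x''=x+d'',\qquad\zeta=n^-+\xi.$$
The function pulls back to zero. Indeed $D_v\perp E_v$, and $n^-$ is $H$-invariant, hence orthogonal to $D_{v,P}$ and $D_{v,w''}$.

On the support, (4) gives $d'=d''=d$ and $\xi\in E_{v,w''}$. Since $[x,n^-]=0$, it also gives
$$[d,n^-]+[x,\xi]+[d,\xi]=0.$$
Suppose $d\neq0$, and let $d_k$ be its component of highest $c$-degree. As $\xi$ has negative degrees, the degree $k$ part reads $[d_k,n^-]+[x,\xi]_k=0$. The two terms lie in $\operatorname{im}\operatorname{ad}n^-$ and $\ker\operatorname{ad}n^+$, which meet trivially. So $d_k\in\ker\operatorname{ad}n^-\cap\operatorname{im}\operatorname{ad}n^+=0$, a contradiction. Hence $d=0$ and $[x,\xi]=0$. ∎

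## 5. Computations of $L$-factors

In this section $M$ is arbitrary. Let $\ell_w=\prod_v\ell_{v,w}$ be the complete $L$-function, and let $W_\sigma\subset W(M)$ be the stabilizer of $\sigma$. For $y\in W_\sigma$, Chebotarev's theorem gives $\mathfrak g_a\circ\varphi\cong\mathfrak g_{ya}\circ\varphi$. So $\ell_w$ and $\ell_{v,w}$ satisfy the symmetry (1) for $W_\sigma$, and $W_\sigma$ permutes the weights of $\mathfrak h$, $V$ and $Y$.

**Lemma 5.1.** *We have*
$$\frac{\ell_{\bar w''}}{\ell_w}\sim\frac{\lambda(\mathfrak h_{w''})}{\lambda(\mathfrak h_{\bar w})}\cdot\frac{\lambda(V_{\bar w})}{\lambda(V_{w''})}\cdot\frac{\lambda(Y_{\bar w})\lambda(Y_{\bar w''})}{\lambda(Y)}.\tag{5}$$
*The implied unit has the form $p_wp'_{w''}$, with $p_{wy}(u)=p_w(yu)$ for $y\in W_\sigma$.*

*Proof.* Apply Grothendieck's formula to $L(1+a(c)+a(u),\mathfrak g_a\circ\varphi)$. By purity [De, 3.2.3], the group $H^i$ contributes a zero or pole at $u=0$ only if $1+a(c)=i/2$. The groups $H^2$, $H^1$ and $H^0$ contribute the $a$-weight spaces of $\mathfrak h$, $Y$ and $V^*$ respectively. Hence
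$$\ell_w\sim\frac{\lambda(Y_w)}{\lambda(\mathfrak h_w)\lambda(V_{\bar w})}.$$
Now use $\lambda(Y_w)\lambda(Y_{\bar w})=\lambda(Y)$, and the fact that $\lambda(\mathfrak h_w)\lambda(\mathfrak h_{\bar w})$ is independent of $w$. ∎

**Remark 5.2.** Decompose $\mathfrak g=\bigoplus_i\theta_i\boxtimes\varrho_i\boxtimes S_{d_i}$ under $\mathcal S_\psi\times W_F\times\mathrm{SL}_2$. Then $Y$ contains $\theta_i$ exactly $\operatorname{ord}_{1/2}L(s,\varrho_i)$ times for each $i$ with $d_i$ even. Dual pairs cancel in the determinant, and a self-dual summand contributes only when the order is odd. This means that $\varrho_i$ is symplectic with root number $-1$. So $\det(\cdot\,|Y)$ is the character defined in [Ar, §8].

Let $S$ be a finite set of places outside which $\sigma$ and the additive character are unramified. Put $K^S=\prod_{v\notin S}G(\mathfrak o_v)$ and
$$N_{v,w|w'}=\frac{\ell_{v,w'}}{\ell_{v,w}}\,R_{v,w|w'}.$$

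**Lemma 5.3.** *On $K^S$-fixed vectors, the global intertwining operator is*
$$A_{w|w'}=\frac{\ell_w}{\ell_{w'}}\bigotimes_{v\in S}N_{v,w|w'}.\tag{6}$$
*If $c$ is dominant, then $N_{v,w|1}$ and $N_{v,\bar1|w}$ are regular at $u=0$. The representation $\pi_v$ occurs once in $I(\sigma_v)$, and it survives under $N_{v,\bar1|1}$.*

*Proof.* The two sides of (6) are proportional. By the Casselman–Shalika formula, the Whittaker coefficient of the Eisenstein series on $I(w\sigma_u)$ is $\ell_w^{-1}\prod_{v\in S}\ell_{v,w}\Omega_v$ [Sh, Lo]. The functional equation of the Eisenstein series then fixes the constant.

The rank one factors of $N_{v,w|1}$ and $N_{v,\bar1|w}$ belong to roots $a$ with $a(c)\geq0$. If $a(c)>0$, items 3 and 4 of Section 4 show that the factor is a unit times the standard integral. That integral converges because $\sigma_{0,v}$ is tempered. If $a(c)=0$, the factor is a unit times $R$, which is unitary on the unitary axis [Sh] and hence regular. The last assertions follow from the Langlands classification. ∎

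## 6. Arthur's conjecture for generic cuspidal support

We recall the setting of [MW2, II.1–II.2, III.1–III.3]. Let $X$ be the set of Weyl conjugates, on standard Levi subgroups, of unramified twists of $\sigma_0$. It is a finite union of complex tori. For $\chi\in X$, let $\chi^\dagger$ have the same unitary part and the opposite real part. A holomorphic section $f(\chi)\in I(\chi)$ of fixed level defines a pseudo-Eisenstein series $\theta_f$, and
$$\langle\theta_f,\theta_{f'}\rangle=\int_{\operatorname{Re}\chi\gg0}\sum_w\langle f(w\chi^\dagger),A(w,\chi)f'(\chi)\rangle\,d\chi.\tag{7}$$
By adjointness, the integrand is $\langle(\mathcal Af)(\chi^\dagger),f'(\chi)\rangle$, where $(\mathcal Af)(\chi)=\sum_wA(w^{-1},w\chi)f(w\chi)$.

The Weyl-invariant regular functions $z$ on $X$ act by bounded normal operators $\theta_f\mapsto\theta_{zf}$. The discrete spectrum attached to $X$ is the sum of their joint eigenspaces, and $\Pi_\sigma$ is the eigenspace for $z\mapsto z(\sigma)$.

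Let $\operatorname{pr}f$ be the projection of $\theta_f$ to $\Pi_\sigma$. It depends only on a finite jet of $f$ along the orbit of $\sigma$. Let $\mathcal I(\sigma)$ be the space of $K^S$-fixed formal germs along this orbit, written as in (1). Then $\operatorname{pr}$ maps $\mathcal I(\sigma)$ onto the smooth $K^S$-fixed vectors of $\Pi_\sigma$.

### 6.1. Reduction to residues and computations

In the next two lemmas, $M$ is not maximal. Write $\operatorname{Res}_{w''}$ for the residue of Definition 2.1 with $\rho$ positive on $\mathfrak u_{w''}$. For $f\in\mathcal I(\sigma)$ and a formal family $l$ of smooth linear forms on $I(\bar w''\sigma_u)$, put
$$r(f,l)=\operatorname{Res}_{w''}\sum_{w\in W(M)}l(A_{\bar w''|w}f_w).$$

**Lemma 6.1.** *The residue $r(f,l)$ exists, and $r(zf,l)=z(\sigma)r(f,l)$ for invariant $z$. It vanishes unless a parameter $\psi$ as in Conjecture 1.1 exists and has $\operatorname{eu}_\psi\neq0$.*

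*Proof.* By Proposition 4.3(a), we can treat each coset $w'W(H)$ separately. We may assume that $f_{w'}$ and $l$ are pure tensors.

The space $E_{v,\bar w}$ is dual to $V_{v,w}/D_{v,w}$. So (3), (5), (6) and Proposition 4.3(b) express the sum over the coset as an $\mathcal O$-combination of the functions
$$\lambda(\mathfrak h_{w''})\sum_{w\in w'W(H)}\frac{p_w\,\lambda(V_{\bar w})}{\lambda(\mathfrak h_{\bar w})\lambda(V_{w''})}\cdot\frac{\lambda(Y_{\bar w}^{\ \vee})\lambda(Y_{\bar w''}^{\ \vee})}{\lambda(Y)}\cdot\prod_{v\in S}\frac{[\mathcal P_v](w)}{\lambda(E_v)\lambda(D_{v,w})\lambda(D_{v,w''})}.\tag{8}$$
Here $Y_{\bar w}^{\ \vee}$ is the dual of $Y_{\bar w}$, and $p_{wy}(u)=p_w(yu)$. So $p$ is the family of restrictions of a class in $\hat K^T(\mathcal B')$.

We construct a class whose character is this sum.

1. The Koszul complex of the section $x\bmod V_P$ on $\mathcal B'\times V_{w''}$ gives a class on $Z$. Multiply it by $p$.
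2. Pull back to $Z\times Y$, and apply the periodic complex $\mathbb S(Q_x,Y_P)\otimes\mathbb S(-Q_x,Y_{w''})$, where $Q_x(y)=\omega(y,xy)$. Both subspaces are isotropic, since positive weights cannot sum to zero.
3. Pull back and apply the complexes $\mathcal P_v$, one after another.

The radical of $Q_x$ is the kernel of $x$ on $Y$. By Lemma 2.4(a) and Proposition 4.3(b), the resulting class is supported in $\mathcal B'\times\mathcal C$, where $\mathcal C$ is the variety of Section 2.1 for
$$E=Y\oplus\bigoplus_{v\in S}E_v.$$
Let $\alpha$ be its direct image on $\mathcal C$. By the localization formula, (8) equals $\lambda(\mathfrak h_{w''})\operatorname{ch}\alpha$.

Proposition 2.2 shows that the residue exists. It vanishes unless some $x\in V^\circ$ has finite stabilizer, that is, unless $\psi$ exists. An invariant function acts on $K(H/B)$ by its value at the origin, which gives $r(zf,l)=z(\sigma)r(f,l)$.

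Finally, let $Z^\circ$ be the part of $Z$ over $V^\circ$. It is cut out transversally, so the Koszul class there is the structure sheaf. Let $\mathcal B'_\psi$ and $\mathcal B''_\psi$ be the parts of $\mathcal B_\psi$ in the orbits of $w'$ and $w''$. They are unions of components of the fixed locus of $c$ on a Springer fibre of $J$. By [DLP], their $K$-theory agrees with their cohomology, so
$$\hat K^T(Z^\circ)\cong H^*(\mathcal B'_\psi\times\mathcal B''_\psi)^{H_{x_\psi}}.$$
If $\operatorname{eu}_\psi=0$, then Lemma 2.4(b) shows that the class from the second step vanishes in this group. So $\alpha$ vanishes over $V^\circ$, and the residue is zero. ∎

**Lemma 6.2.** *We have $\operatorname{pr}f=0$ if and only if $r(f,l)=0$ for all $w''$ and $l$.*

*Proof.* Let $f_1,f_2$ be germs at single points $\chi_1,\chi_2$ of the orbit of $\sigma$. Represent $f_i$ to high order by a regular section supported on the component of $\chi_i$. We may require that it vanishes to high order at all other conjugates of $\sigma$ and $\sigma^\dagger$. We may also require that it cancels all polar divisors of the $A(w,\cdot)$ that do not pass through $\chi_i$.

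Let $\chi_i^0$ be the unitary part of $\chi_i$, and put
$$f_{i,t}=\Gamma_{i,t}f_i,\qquad\Gamma_{i,t}(\chi)=\sum_{\nu:\ \chi=\chi_i^0|\cdot|^\nu}e^{t((\nu,\nu)-(c,c))}.$$
The function $\Gamma_{i,t}$ is invariant under the stabilizer of $\chi_i$, and $\Gamma_{i,t}(\chi_i)\to1$. Hence $\operatorname{pr}f_{i,t}\to\operatorname{pr}f_i$.

Let $\frac12\le s/t\le2$, and consider (7) for $f_{1,t}$ and $f_{2,s}$. The remaining poles lie on hypertori of positive roots through $\chi_2$. So we can move the contour to $\operatorname{Re}\chi_2+\rho/(s+t)$, with $\rho$ regular dominant. There both Gaussians are bounded, and $A(w,\chi)f_2(\chi)$ is bounded by a power of $t$.

The factor $\Gamma_{2,s}$ is exponentially small away from $\chi_2$. Near $\chi_2$, the factor $\Gamma_{1,t}(w\chi^\dagger)$ is exponentially small unless $w\chi_2^0=\chi_1^0$. Among the remaining terms, those with $w\chi_2^\dagger\neq\chi_1$ are $O(t^{-1/2})$, by the vanishing of $f_1$. Therefore
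$$\langle\theta_{f_{1,t}},\theta_{f_{2,s}}\rangle=r+O(t^{-1/2}),\tag{9}$$
where $r$ is as follows. It is zero if $\sigma^\dagger$ is not conjugate to $\sigma$. Otherwise, write $\chi^\dagger=\bar w''\sigma_u$ near $\chi_2$. The product of the Gaussians is then $e^{(s+t)(2(c,u)+(u,u))}$, up to an exponentially small error. So $r$ is a positive constant times $r(f_1,l)$, with $l=\langle\cdot,f_2(\chi)\rangle$.

Take $f_1=f_2$. Then (9) gives $\|\theta_{f_{1,2t}}-\theta_{f_{1,t}}\|=O(t^{-1/4})$, so $\theta_{f_{1,2^n}}$ converges. Apply (9) to $(z-z(\sigma))f_1$ and use Lemma 6.1. This shows that the limit lies in $\Pi_\sigma$. The limit is therefore $\operatorname{pr}f_1$, and $r=\langle\operatorname{pr}f_1,\operatorname{pr}f_2\rangle$ in general.

This proves the lemma when $\sigma^\dagger$ is conjugate to $\sigma$, because every $l$ arises from some $f_2$. Otherwise $\operatorname{pr}=0$, and we must check that all residues vanish. If $V^\circ$ were nonempty, then $-c\in W(J)c$. Proposition 4.3(a) with $c=0$ shows that $W(J)$ fixes $\sigma_0$, so $\sigma^\dagger$ would be conjugate to $\sigma$. Hence $V^\circ$ is empty, and Lemma 6.1 applies. ∎

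**Theorem 6.3.** *The assertions of Theorem 1.2 hold.*

*Proof.* We may assume that $c$ is dominant.

**Maximal Levi subgroups.** Here the residual spectrum is given by the residues of $A_{\bar1|1}$ at the points $c>0$ [MW2]. By Lemma 5.3, the local factors in (6) are regular, with images $\pi_v$. By Lemma 5.1, the scalar factor is a unit times $\lambda(Y)/\lambda(V)$.

Since $J$ has rank one, there is a pole exactly when $V\neq0$ and $Y=0$. The first condition says that $\psi$ exists. Then $\mathcal B_\psi$ is a point with $Y_P=0$, so the second says that $\operatorname{eu}_\psi\neq0$, and it implies $\varepsilon_\psi=1$. All assertions follow. From now on, $M$ is not maximal.

**Part (a).** This follows from Lemmas 6.1 and 6.2, applied with $S$ arbitrarily large.

**Reduction of (b) and (c) to scalars.** Choose a level at which $\pi_S=\bigotimes_{v\in S}\pi_v$ has fixed vectors. Complete the Hecke algebra of that level at the point of the Bernstein centre defined by $\pi_S$. Let $\mathbf e$ be a primitive idempotent attached to $\pi_S$. The multiplicity of $\pi_\psi$ in $\Pi_\sigma$ is the dimension of $\operatorname{pr}(\mathbf e\mathcal I(\sigma))$.

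By Lemma 5.3, each $\mathbf eI(w\sigma_u)$ is free of rank one over $\mathcal O$, and the operators $\bigotimes_vN_{v,w|1}$ identify these lines. The group $W_\sigma$ acts semilinearly on the common line.

This action is trivial at $u=0$. Indeed, $W_\sigma$ lies in the Weyl group of $M_c$, and the operators $R$ preserve the Jacquet integral, so they fix $\delta_v$ pointwise. Averaging gives an invariant generator of the line.

Thus $\mathbf e\mathcal I(\sigma)$ is the space of families $f_w\in\mathcal O$ with $f_{wy}(u)=f_w(yu)$ for $y\in W_\sigma$. By (6), the residues $r(f,l)$ become
$$\operatorname{Res}_{w''}\Big(p\sum_w\frac{\ell_{\bar w''}}{\ell_w}f_w\Big),\qquad p\in\mathcal O.$$
This is a sum of expressions (8) without local factors. We absorb equivariant units into $f$ and $p$. By Proposition 2.2, Lemma 2.4(b) and Riemann–Roch, the residue is
$$|H_{x_\psi}|^{-1}\Big(\int_{\mathcal B_\psi}b\operatorname{eu}_\psi[f]\Big)\Big(\int_{\mathcal B''_\psi}b\operatorname{eu}_\psi[p]\Big).\tag{10}$$
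Here $[f]$ and $[p]$ are the characteristic classes defined by $f$ and $p$, and $b$ is an invertible $\mathcal S_\psi$-invariant class.

**Part (b).** By (10) and Lemma 6.2, $\operatorname{pr}$ factors on $\mathbf e\mathcal I(\sigma)$ through a single linear form. So the multiplicity is at most one.

If $Y=0$, then $\operatorname{eu}_\psi=1$ and $b$ is the Todd class. The orbits with $V_w=V$ lie entirely in $\mathcal B_\psi$. On them, let $f_w$ be the product of the roots in $\mathfrak h_w$, and put $f_w=0$ on the other orbits. Each of these orbits contributes the same number $\pm|W(H)|$ to the first integral. Taking $w''=1$ and $p=f_1$ makes (10) nonzero.

**Part (c).** Restriction from the homogeneous bundle $\{(P,x):x\in V_P\}$ to its open part over $V^\circ$ is surjective in $H$-equivariant $K$-theory. Together with [DLP], this shows that characteristic classes fill $H^*(\mathcal B_\psi)^{H_{x_\psi}}$.

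Since $V^\circ$ is a single $H$-orbit, $Z_{G^\vee}(\varphi|\cdot|^c)=H\mathcal S_\psi$. The hypothesis on stabilizers therefore shows that the classes $[f]$ fill exactly $H^*(\mathcal B_\psi)^{\mathcal S_\psi}$.

The class $b\operatorname{eu}_\psi$ transforms by $\varepsilon_\psi$. By Poincaré duality, the first factor of (10) is a nonzero linear form in $f$ exactly when $\operatorname{eu}_\psi\neq0$ and $\varepsilon_\psi=1$. In that case some orbit contributes a nonzero term to it, so the second factor is also nonzero for a suitable $w''$ and $p$. Lemma 6.2 completes the proof. ∎
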